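# Memory and rejuvenation in the Glauber dynamics of the GREM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study single spin-flip Glauber dynamics of the Generalized Random Energy Model (GREM), with any number of levels, when the temperature is changed finitely many times. The time scales are exponential in the volume and too short for any level to reach its ground state. We prove the two effects seen in temperature cycling experiments on spin glasses. Cooling freezes the first levels and restarts the others, which then evolve as if they had just been quenched from infinite temperature (rejuvenation). After reheating, the law of the process is asymptotically the same, in total variation, as if the cold period had been cut out (memory). When only the last level restarts, its correlation function under Metropolis dynamics obeys the arcsine law, with the age counted from the temperature step.

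## 1. Introduction

A spin glass quenched to a low temperature ages: its relaxation time grows with the time elapsed since the quench. Two further effects appear when the temperature is changed during the experiment [15, 20]. If the sample is cooled, aging starts again, as though the time spent at the first temperature did not count. This is *rejuvenation*. If it is then warmed back, the earlier relaxation resumes where it had stopped. This is *memory*. Several stops made while cooling can be read back while heating, whereas a period at a higher temperature erases what came before. How these effects can coexist in a microscopic model has long been debated (see [16]).

The classical explanation is hierarchical [4, 20]. The states are arranged on a tree, and cooling freezes the levels that were aging while it drives deeper levels out of equilibrium. This picture has been tested numerically on trap models, whose transitions are designed to follow the tree [18, 19]. The effects have also been studied through mean-field dynamical equations [7] and in large simulations [14].

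The rigorous results on activated aging that we know of are all at constant temperature. They cover random hopping dynamics of the REM [2], of $p$-spin models [1] and of a log-correlated field [6], as well as trap models on trees [10, 13]. For Metropolis dynamics of the REM, Černý and Wassmer [5] proved convergence of a clock process, and Gayrard [12] proved the arcsine law. For Metropolis dynamics of the GREM, Nascimento and Fontes [17] bounded the spectral gap. Closest to the present work is that of Fontes and Gayrard [9], continued in [8], on a hierarchical hopping dynamics of the two-level GREM near equilibrium.

Here we prove memory and rejuvenation for ordinary Glauber dynamics of the GREM. To our knowledge this is the first proof of these effects for a microscopic spin glass dynamics.

We take the organizing idea from [9]. There the process is followed on a *Top* of deep states, and the number of moves needed to leave a first-level state is compared with the number needed to find a deep state inside it. The comparison decides which levels move, and an *entrance law* shows what the process forgets between visits to the Top. We make this comparison at every level, and apply it to the Top of one temperature while the dynamics runs at another. From [5] we take the accelerated chain of Section 5 and the conditioning used in Section 7.

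### 1.1. The model

Fix $k\ge1$ and numbers $a_j,p_j>0$ with $\sum_j p_j=1$. Write $N=N_1+\dots+N_k$ with $N_j/N\to p_j$, and split $\sigma\in V=\{-1,1\}^N$ into blocks $\sigma_1\cdots\sigma_k$.

A *node* of level $j$ is a string $w=\sigma|_j=\sigma_1\cdots\sigma_j$. The root has level $0$ and the configurations are the *leaves*. We write $w^-$ for the parent of $w$, $[w]$ for the set of leaves below $w$, and $\mu_w$ for the uniform law on $[w]$. A node of level $j$ has $n_j=2^{N_{j+1}+\dots+N_k}$ leaves below it.

The nodes of level $j\ge1$ carry independent centered Gaussian variables $X_w$ of variance $a_jN$, and $H(\sigma)=-\sum_jX_{\sigma|_j}$. At inverse temperature $b>0$, a node $w$ of level $j$ has weight
$$\tau(w)=\exp\Big(b\sum_{i\le j}X_{w|_i}\Big).$$
The process jumps from $\sigma$ to each neighbor $\sigma'$ at rate $\psi(\tau(\sigma')/\tau(\sigma))$. Here $\psi$ is nondecreasing and, for some $c_0>0$,
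$$\psi(x)=x\psi(1/x),\qquad c_0(1\wedge x)\le\psi(x)\le1\wedge x .$$
Metropolis dynamics is $\psi(x)=1\wedge x$, and heat-bath dynamics is $\psi(x)=x/(1+x)$.

We write $\mathbf P,\mathbf E$ for the environment, $\mathbb P,\mathbb E$ for the process in a fixed environment, $P_t$ for the semigroup, and $\|\cdot\|$ for total variation distance. The overlap of the $j$-th blocks is $q_j(\sigma,\sigma')=\sigma_j\cdot\sigma_j'/N_j$. Almost sure statements hold for any coupling of the environments at different $N$.

### 1.2. Heuristics

A node of level $j$ with $X_w=yN$ is left after about $e^{byN}$ moves among the typical leaves of $[w]$. Suppose that the available time allows $e^{u_{j+1}N}$ such moves. Then nodes deeper than $\theta_j=u_{j+1}/b$ cannot be left. If $\theta_j$ exceeds the equilibrium depth $a_jb$, the level is in equilibrium. Otherwise the process sits at depth $\theta_j$, and the level ages.

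Cooling lowers every threshold $\theta_j$, so a level that was aging freezes. A later level that was in equilibrium may remain free, and it then starts to look for deeper traps. Reheating restores the thresholds. All traps found in the cold are released, and the process is back in the node where it was frozen.

### 1.3. A cycle in the two-level GREM

Let $k=2$. Run the dynamics at $b$, then at $b'>b$, then at $b$ again, for times $t_1,t_2,t_3$ of the form $e^{\gamma N+o(N)}$. Suppose that the stages are admissible in the sense of Section 2.1 and that
$$a_2bb'<\gamma<\min\{a_2b'^2,\ (a_1+a_2/2)b^2\}.$$
Our results then give the following.

* During the first stage the first level ages and the second is in equilibrium.
* During the second stage the first level is frozen and the second ages afresh. For Metropolis dynamics, its correlation function is an arcsine law that does not depend on $t_1$.
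* The configurations at the ends of the first and third stages have asymptotically the same joint law as those at times $t_1$ and $t_1+t_3$ of a run at constant temperature.

An example is $p_1=1/2$, $a_1=3/4$, $a_2=1/4$, $b=1.5$, $b'=1.8$, $\gamma=0.7$. Here $b$ lies between the two static transitions and $b'$ lies beyond both.

### 1.4. Organization

Section 2 states the results. Section 3 states the entrance law on which they rest. Section 4 prepares the tools and Section 5 proves the entrance law. Section 6 deduces memory and rejuvenation, and Section 7 proves the arcsine law. An appendix contains an estimate on the semigroup.

## 2. Temperature protocols. Main results

### 2.1. Choice of parameters

A *stage* $\pi=(b,\gamma)$ is a run at inverse temperature $b$ for a time $t=t_N$ with $N^{-1}\log t\to\gamma>0$. Set $u_{k+1}=\gamma$ and, for $j=k,\dots,1$,
$$\theta_j=\frac{u_{j+1}}b,\qquad x_j=\min\{\theta_j,a_jb\},\qquad u_j=u_{j+1}-bx_j+\frac{x_j^2}{2a_j}.\tag{2.1}$$
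Equivalently, $u_j=\min_{x\ge0}\{x^2/2a_j+(u_{j+1}-bx)^+\}$. Hence $0<u_j\le\theta_j^2/2a_j$. Also, $\theta_j$ is continuous, strictly increasing in $\gamma$ and strictly decreasing in $b$. We say that level $j$ *ages* if $x_j=\theta_j$.

Put $\Sigma_j(x)=p_j\log2-x^2/2a_j$. The stage is *admissible* if $\Sigma_j(x_j)>0$ for all $j$, that is, if no level reaches its ground state. At every temperature, all small $\gamma$ are admissible. If $b^2<\min_j(2p_j\log2)/a_j$, every $\gamma$ is.

A *protocol* is a finite sequence of admissible stages $\pi_1,\pi_2,\dots$, started from the uniform law. Let $\sigma^{(r)}$ be the configuration at the end of stage $r$. For $y\in[0,\infty)^k$ set
$$J(y,\pi)=\max\{j:\ y_j\ge\theta_j(\pi)\},\qquad\max\emptyset=0 .$$
Starting from $y^0=0$, define
$$J_r=J(y^{r-1},\pi_r),\qquad y^r_j=\begin{cases}y^{r-1}_j,&j\le J_r,\\ x_j(\pi_r),&j>J_r.\end{cases}$$
Stage $r$ is *marginal* if $J_r\ge1$ and $y^{r-1}_{J_r}=\theta_{J_r}(\pi_r)$.

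### 2.2. Rejuvenation

**Theorem 2.1 (Freezing and rejuvenation).** *Suppose that none of the stages $1,\dots,r$ is marginal. Then the following hold $\mathbf P$-almost surely.*

*(i) For every $j$, $X_{\sigma^{(r)}|_j}/N\to y^r_j$ in $\mathbb P$-probability.*

*(ii) The first $J_r$ blocks of $\sigma^{(r-1)}$ and $\sigma^{(r)}$ coincide with probability tending to one. For $j>J_r$, $q_j(\sigma^{(r-1)},\sigma^{(r)})\to0$ in probability.*

*(iii) Replace the blocks $j>J_r$ by independent uniform spins at the start of stage $r$. This changes the joint law of the earlier trajectory and of the trajectory from the end of stage $r$ on by $o(1)$ in total variation.*

To see that aging restarts, let $\ell$ be the last level that ages in $\pi_r$, and suppose that $\ell>J_r$. Continue at the same temperature for a time $e^{\gamma'N}$. Then $J_{r+1}=\ell$ if $\gamma'$ is slightly smaller than $\gamma_r$, and $J_{r+1}=J_r$ if it is slightly larger. So on the exponential scale, the blocks $J_r+1,\dots,\ell$ decorrelate after a time equal to the time elapsed since the step. Their depths are those of a direct quench.

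When only the last level restarts, we obtain the exact correlation function. Let
$$\mathrm{Asl}_\alpha(x)=\frac{\sin\pi\alpha}\pi\int_0^xv^{\alpha-1}(1-v)^{-\alpha}\,dv .$$

**Theorem 2.2 (Arcsine law after the step).** *Consider Metropolis dynamics with $k\ge2$. Suppose that none of the stages $1,\dots,r$ is marginal, that $J_r=k-1$, and that $\alpha=\gamma_r/(a_kb_r^2)<1$. Count time from the start of stage $r$, and prolong that stage as needed. Then for all $s,s'>0$, almost surely,*
$$\mathbb P\big(\sigma(st_r)=\sigma((s+s')t_r)\big)\to\mathrm{Asl}_\alpha\Big(\frac s{s+s'}\Big).$$

This is the law found in [12] for a REM quenched from infinite temperature.

### 2.3. Memory

**Theorem 2.3 (Memory).** *Suppose that none of the stages $1,\dots,r$ is marginal and that $\theta_j(\pi_r)<\theta_j(\pi_{r+1})$ for all $j$. Consider the joint law of the trajectory before stage $r$ and of the trajectory from the end of stage $r+1$ on. Almost surely, deleting stage $r$ from the protocol changes this law by $o(1)$ in total variation.*

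The condition on the thresholds holds if $\gamma_r=\gamma_{r+1}$ and $b_r>b_{r+1}$. It is an open condition, so the cold stage may even last exponentially longer than the warm one. Stage $r+1$ is allowed to be marginal, as it is when it returns to a temperature at which a level was aging.

**Corollary 2.4 (Arbitrary protocols).** *Let all stages have the same exponent $\gamma$. Assume that $a_jb\ne\theta_j(b',\gamma)$ for all $j$ and all inverse temperatures $b<b'$ of the protocol. Say that a stage survives if no later stage is strictly warmer. Then, almost surely, the joint law of the configurations at the ends of the surviving stages is within $o(1)$, in total variation, of its law under the protocol made of these stages only.*

Thus a cold period is forgotten and the times spent before and after it add up, whereas a warm period erases the aging that preceded it. This is the asymmetry seen in experiments.

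**Remark 2.5 (Multiple memory).** Let all $a_j$ equal $a$, let $\gamma$ be small, and choose generic $b_j$ slightly larger than $\big(2\gamma/(a(k-j+2))\big)^{1/2}$. By (2.1), the last level that ages at $b_j$ is $j$, and cooling from $b_j$ to $b_{j+1}$ freezes exactly $j$ levels. In the protocol $b_1,\dots,b_k,\dots,b_1$, every cooling step therefore restarts aging, and every stop is resumed on the way back.

**Remark 2.6.** We do not treat non-admissible stages, which include the extreme time scales of [9]. The exact correlation function is computed only in the situation of Theorem 2.2.

## 3. Entrance law. Main result

For $y\in[0,\infty)^k$ and $\delta>0$, the *Top* at depth $y$ is
$$\mathcal T(y,\delta)=\{z\in V:\ |X_{z|_j}-y_jN|\le\delta N\text{ for all }j\}.$$
Put $\Sigma(y)=\sum_j\Sigma_j(y_j)$.

**Definition 3.1.** A sequence $m$ of probability measures on $V$ has *profile* $y$ if, for all $\delta,\eta>0$,
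$$m(\mathcal T(y,\delta))\to1,\qquad\max\{m(Z):\ |Z|\le e^{(\Sigma(y)-\eta)N}\}\to0 .$$

The uniform law has profile $0$ almost surely, by Lemma 4.1(ii) below.

**Proposition 3.2.** *Let $m$ be uniform and $y=0$, or let $m$ have profile $y$ almost surely, with $y_j>0$ and $\Sigma_j(y_j)>0$ for all $j$. Let $\pi$ be an admissible stage of duration $t$, and let $J=J(y,\pi)$. Almost surely:*

*(a) $\sum_zm(z)\,\|P_t(z,\cdot)-\mu_{z|_J}P_t\|\to0$.*

*(b) Suppose that $J=0$ or $y_J>\theta_J$. Then $mP_t$ has profile $(y_1,\dots,y_J,x_{J+1},\dots,x_k)$. Under $\mathbb P_m$, we have $\sigma(t)|_J=\sigma(0)|_J$ with probability tending to one, and $q_j(\sigma(0),\sigma(t))\to0$ in probability for $j>J$.*

## 4. Entrance law. Key tools

We write $A\lesssim B$ if $A\le e^{o(N)}B$, with a deterministic $o(N)$ that does not depend on the nodes or functions involved. Constants $c,C>0$ may change from line to line, and $N$ is always large. Two nodes of the same level are *near* if their Hamming distance is at most $\sqrt N$. The number of nodes near a given one is $\lesssim1$.

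The conductance $\omega(z,z')=\tau(z)\psi(\tau(z')/\tau(z))$ of an edge is symmetric, and lies between $c_0$ and $1$ times $\tau(z)\wedge\tau(z')$. Let $\omega(\partial Z)$ be the total conductance of the edges leaving $Z$. Let
$$\mathcal D(f)=\sum_{\text{edges}}\omega(z,z')(f(z)-f(z'))^2,$$
and let $\mathcal D_v(f)$ be the same sum restricted to the edges inside $[v]$.

### 4.1. Properties of the landscape

A node is *large* if $|X_w|>N/\log N$. Let $\mathcal H_j$ be the set of leaves $z$ such that $z|_i$ is large for some $i\ge j$. Its connected components are the *$j$-clusters*. They play the part of the valleys of [12]. Fix $x_j^\dagger$ with $\Sigma_j(x_j^\dagger)>0$, larger than the depths $x_j,y_j$ in Proposition 3.2.

**Lemma 4.1.** *There is an event $\Omega_N$ with $\mathbf P(\Omega_N^c)\le e^{-N\log N}$ on which the following hold for every $j$.*

*(i) $|X_w|\le N\log N$ for all $w$.*

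*(ii) Among the $N_j$ neighbors of a leaf obtained by a flip in block $j$, at most $\log^5N$ belong to $\mathcal H_j$.*

*(iii) If $z$ and $z'$ belong to, or are adjacent to, the same $j$-cluster, then $z|_j$ and $z'|_j$ are near.*

*(iv) For every node of level $j-1$ and every integer $|i|\le x_j^\dagger N$, the number of its children with $X_w\in[i,i+1)$ is within a factor $2$ of its mean.*

*Proof.* Part (i) is a union bound. Part (iv) follows from Chernoff's bound, since the means are exponentially large.

Let $L=\lceil\log^4N\rceil$ and $R=(4L)^k+2$. Call a set of nodes of one level $R$-connected if it is connected by steps of length at most $R$. There are at most $2^N(2LN^R)^L$ such sets of size $L$, and a node is large with probability at most $2e^{-cN/\log^2N}$. So outside an event of probability $e^{-cN\log^2N}$, every $R$-connected set of large nodes has fewer than $L$ elements. This gives (ii), because the prefixes of those neighbors at any level $i\ge j$ are distinct and at mutual distance $2$.

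For (iii), we show by downward induction that the projection of a $j$-cluster to level $j$ has diameter at most $(4L)^{k-j+1}$. The case $j=k$ is immediate. Let $d$ be the bound for $j+1$, and consider a path in $\mathcal H_j$. Between visits to leaves whose level-$j$ prefix is large, the path stays in a single $(j+1)$-cluster. These large prefixes therefore form a $(d+2)$-connected set. Hence the projected path has diameter at most $(d+2)(L+1)\le4Ld$. ∎

### 4.2. Typical nodes

Let $\mathbf P^w$ be $\mathbf P$ conditioned on $|X_{w|_i}-y_iN|\le\varepsilon_iN$ at every level $i$ up to that of $w$. Bounds of the form $e^{-cN}$ under $\mathbf P^w$ are always meant for all sufficiently small $\varepsilon_i>0$, with $c$ *independent of the $\varepsilon_i$*. A property of the nodes of level $j$ is *typical* if it fails with $\mathbf P^w$-probability at most $e^{-cN}$.

**Lemma 4.2.** *Let $m$ be as in Proposition 3.2. Almost surely, for each $\eta>0$, sets of at most $\exp N(\sum_{i\le j}\Sigma_i(y_i)-\eta)$ nodes of level $j$ have uniformly vanishing $m$-mass. For each typical property, the $m$-mass of the nodes that lack it tends to zero almost surely.*

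*Proof.* By Lemma 4.1(iv), a node of level $j$ has at most $\exp N(\sum_{i>j}\Sigma_i(y_i)+C\varepsilon)$ leaves in $\mathcal T(y,\varepsilon)$. Taking $\varepsilon$ small gives the first claim.

The expected number of level-$j$ nodes that satisfy the conditioning and lack the property is at most $\exp N(\sum_{i\le j}\Sigma_i(y_i)+C\varepsilon-c)$. Markov's inequality and the Borel–Cantelli lemma reduce the second claim to the first. ∎

### 4.3. Poincaré inequalities

For a node $v$ of level $J$, set
$$\nu_v(z)=\Big(1\wedge\frac{\tau(z)}{\tau(v)}\Big)\mathbf 1_{[v]}(z),\qquad S_v=\tau(v)\,n_J\,e^{-u_{J+1}N}.$$
Let $\hat\nu_v$ be $\nu_v$ normalized to a probability, and write $\bar f_v=\hat\nu_v(f)$. If $v$ is a leaf, $\hat\nu_v$ is the point mass at $v$.

**Lemma 4.3.** *On $\Omega_N$, for all $v$ and $f$, we have $\nu_v([v])\gtrsim n_J$ and*
$$\tau(v)\sum_z\nu_v(z)(f(z)-\bar f_v)^2\lesssim\mathcal D_v(f).\tag{4.1}$$
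*For an admissible stage we also have*
$$S_v\,\bar f_v^{\,2}\lesssim\mathcal D_v(f)+t^{-1}\sum_{z\in[v]}\tau(z)f(z)^2.\tag{4.2}$$

*Proof.* Everything is trivial for leaves, so let $j=J+1\le k$. The proof of (4.1) adapts the path arguments of [5, 11].

Call $z\in[v]$ *plain* if $z\notin\mathcal H_j$. A plain leaf has weight $\tau(v)e^{o(N)}$. By Lemma 4.1(ii) and double counting, all but a fraction $o(1)$ of $[v]$ is plain. This gives the bound on $\nu_v([v])$.

Each $z\in[v]$ has a plain neighbor $g(z)$ in block $j$, and $\omega(z,g(z))\gtrsim\tau(v)\nu_v(z)$. Hence
$$\tau(v)\sum_z\nu_v(z)\big(f(z)-f(g(z))\big)^2\lesssim\mathcal D_v(f).$$
If $z,z'\in[v]$ are neighbors, a geodesic from $g(z)$ to $g(z')$ has at most four vertices. By Lemma 4.1(ii), some flip in block $j$ makes all of them plain. So $g(z)$ and $g(z')$ are joined by a path of at most five steps through plain leaves, and each edge is used by $N^{O(1)}$ such paths. The Poincaré inequality for the uniform measure on the cube $[v]$, applied to $f\circ g$, now gives (4.1).

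We prove (4.2) by downward induction. Let $\mathcal C$ be the set of children $w$ of $v$ with $\lfloor X_w\rfloor=\lfloor x_jN\rfloor$. For these, $\nu_w\le\nu_v$. By (4.1), Jensen's inequality and the induction hypothesis, the right side of (4.2) is
$$\gtrsim\sum_{w\in\mathcal C}\Big[\tau(v)n_j(\bar f_w-\bar f_v)^2+S_w\bar f_w^{\,2}\Big].$$
Since $bx_j\le u_{j+1}$, we have $S_w\lesssim\tau(v)n_j$. The sum is therefore $\gtrsim\bar f_v^{\,2}\sum_{w\in\mathcal C}S_w$. By Lemma 4.1(iv) and (2.1), $\sum_{w\in\mathcal C}S_w\gtrsim S_v$. ∎

### 4.4. Basins

Fix a stage, not necessarily admissible, and a small $\delta>0$. Put $\delta_j=\delta^{k+3-j}$. A node of level $j$ is *too deep* if $X_w>(\theta_j+\delta_j)N$.

Let $v$ be the root, or a node of level $J\ge1$ considered under $\mathbf P^v$ with all $y_i>0$. Define four sets.

* $D_v$ is the $J$-cluster containing $[v]$. For the root, $D_v=V$.
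* $B_v$ is the union, over $i>J$, of the $i$-clusters in $D_v$ that contain $[w]$ for some too deep $w$ of level $i$.
* $G_v=D_v\setminus B_v$.
* $W_v=\{z\in[v]:\ |X_{z|_j}-x_jN|\le\delta N\text{ for all }j>J\}$.

The sets $\mathcal H_i$ decrease with $i$. So if a leaf in or adjacent to $D_v$ has a too deep prefix at a level greater than $J$, it belongs to $B_v$.

Fix $\kappa>0$ smaller than half of every positive depth under consideration. Call $v$ *isolated* if, for $1\le i\le J$, every $w\ne v|_i$ near $v|_i$ has $X_w\le\kappa N$. Let $\mathcal O_v$ be the event that $\Omega_N$ holds and $v$ is isolated. This event is typical. On it,
$$\tau(v')\le e^{-b\kappa N/2}\,\tau(v)\qquad\text{for all }v'\ne v\text{ near }v,\tag{4.3}$$
and the same holds for the ancestors of $v$.

**Lemma 4.4.** *If $v$ is not the root, then $\omega(\partial D_v)\lesssim\tau(v^-)n_J$ on $\mathcal O_v$. For every small $\delta$ there is $c>0$ such that*
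$$\mathbf E^v\Big[\frac{\omega(\partial B_v)}{S_v}+\frac{\tau(G_v\setminus W_v)}{tS_v}+\mu_v(B_v);\ \mathcal O_v\Big]\le e^{-cN},\qquad\mathbf E^v\Big[\frac{\tau(G_v)}{tS_v};\ \mathcal O_v\Big]\le e^{\delta^2N}.$$

*Proof.* By Lemma 4.1(iii), every leaf $z$ in or adjacent to $D_v$ has $z|_J$ near $v$. There are $\lesssim n_J$ leaves with this property, and they satisfy $\tau(z|_J)\le\tau(v)$. The outer endpoint of an edge of $\partial D_v$ is not in $\mathcal H_J$, so its weight is $\lesssim\tau(v^-)$. This proves the first claim.

The energies at levels $l>J$ are independent of the conditioning and of the isolation of $v$. On $(-\infty,\theta_l]$, the function $bx-x^2/2a_l$ is maximal at $x_l$, where it equals $u_{l+1}-u_l$. So for a variable $X$ of level $l$,
$$\mathbf E\big[e^{bX};\,X\le(\theta_l+\delta_l)N\big]\lesssim e^{(u_{l+1}-u_l+b\delta_l)N}.\tag{4.4}$$
Imposing also $|X-x_lN|>\delta N$ gains a factor $e^{-\delta^2N/2a_l}$.

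Multiplying (4.4) over $l>J$ bounds the mean of $\tau(G_v)/tS_v$ by $e^{C\delta^3N}$. The leaves of $G_v\setminus W_v$ gain either the factor just mentioned or, if they lie outside $[v]$, the factor in (4.3). This proves both bounds on the weights.

Now let $z\notin B_v$ be adjacent to an $i$-cluster of $B_v$. Then $z\notin\mathcal H_i$, the prefixes of $z$ at levels $J<l<i$ are not too deep, and $z|_i$ is near a too deep node. The last event depends only on level $i$. Its probability is $\lesssim e^{-(u_i+\theta_i\delta_i/a_i)N}$, because $\theta_i^2/2a_i\ge u_i$. We bound the conductance by $\tau(z)$ and use (4.4). These edges then contribute
$$\lesssim\exp N\Big(b\sum_{J<l<i}\delta_l-\frac{\theta_i\delta_i}{a_i}\Big)$$
to the mean of $\omega(\partial B_v)/S_v$. This is exponentially small, since $\delta_l\le\delta\delta_i$ for $l<i$.

Finally, every leaf of $B_v$ has a prefix near a too deep node. This gives the bound on $\mu_v(B_v)$. ∎

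## 5. Entrance law. Proofs

### 5.1. Marks

Let $v$ be a node that is not a leaf. Observe the process on $[v]$, using the clock that runs at speed $\tau(v)\nu_v(z)/\tau(z)$ when the process is at $z$. The resulting chain is reversible for $\nu_v$. Its Dirichlet form is the trace of $\mathcal D/\tau(v)$ on $[v]$, which is at least $\mathcal D_v/\tau(v)$. By (4.1) and Lemma 4.1(i), there is a deterministic $\Theta=e^{o(N)}$ such that, on $\Omega_N$, this chain is within $1/N$ of $\hat\nu_v$ after time $\Theta$, from any starting point.

Put $\rho=1/(N\Theta)$ and $M=\rho\tau(v)\nu_v$. Place *marks* on the trajectory at rate $M(z)/\tau(z)$ when the process is at $z$, and let $T$ be the time of the first mark. In the new clock the marks have rate $\rho$, so
$$\|\mathbb P_z(\sigma(T)\in\cdot)-\hat\nu_v\|\le2/N\qquad\text{for all }z\in V.\tag{5.1}$$

Choose $\gamma_0<\gamma$ so close to $\gamma$ that $y_j<\theta_j(b,\gamma_0)$ for all $j>J(y,\pi)$. Let $\mathbf e$ be an independent exponential time of rate $\lambda_0=e^{-\gamma_0N}$, and set
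$$h_v(z)=\mathbb P_z(\mathbf e<T).$$

**Lemma 5.1.** *On $\Omega_N$, uniformly in $v$ and $z$, we have $\|P_t(z,\cdot)-\hat\nu_vP_t\|\le h_v(z)+o(1)$.*

*Proof.* Let $f=P_tg$ with $0\le g\le1$, and let $\mathcal L$ be the generator. By Lemma A.1, $\|\mathcal Lf\|_\infty\lesssim1/t$. Dynkin's formula gives
$$|f(z)-\mathbb E_zf(\sigma(T\wedge\mathbf e))|\lesssim\frac1{\lambda_0t}.$$
The right side is exponentially small. Replacing $T\wedge\mathbf e$ by $T$ costs at most $h_v(z)$, and (5.1) finishes the proof. ∎

### 5.2. Release from a trap

In this subsection, $\theta_j,u_j,S_v$ and the basins refer to the stage $(b,\gamma_0)$.

Write $\Delta f(z)=\sum_{z'}\omega(z,z')(f(z)-f(z'))$ and $\mathcal A=\Delta+\lambda_0\tau+M$. Then $\mathcal Ah_v=\lambda_0\tau$, and $\mathcal A^{-1}$ preserves positivity. For any function $g$, put $\varphi=(\lambda_0\tau-\mathcal Ag)^+$. We have $h_v\le g+\mathcal A^{-1}\varphi$. Since $\Delta f$ always sums to zero, $\sum(\lambda_0\tau+M)\mathcal A^{-1}\varphi=\sum\varphi$. Hence
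$$\sum_{z:\,g(z)=0}M(z)h_v(z)\le\sum_z(\lambda_0\tau-\mathcal Ag)^+(z).\tag{5.2}$$

**Lemma 5.2.** *For every $z\in[v]$, we have $\mathbf E^v[\nu_v(z)h_v(z)]\le e^{-cN}$.*

*Proof.* Take $g=\mathbf 1_{V\setminus G_v}$ in (5.2). The right side is at most $\lambda_0\tau(G_v)+\omega(\partial D_v)+\omega(\partial B_v)$. Divide by $\rho\tau(v)|[v]|$ and apply Lemma 4.4 with $\delta$ small. The leaves of $B_v$ and the event $\mathcal O_v^c$ contribute exponentially little, because $\nu_vh_v\le1$. This proves the bound for the average over $z\in[v]$.

The law $\mathbf P^v$ is invariant under multiplication of the blocks below $v$ by fixed signs, and this action is transitive on $[v]$. So the expectation does not depend on $z$. ∎

Now let $w$ be a child of $v$, of level $j$, with $y_j>0$. Let $h^D(z)$ be the probability, starting from $z$, that $\mathbf e$ occurs before $T$ and before the process visits $D_w$. In sums over $\partial D_w$, the outer endpoint is denoted by $z'$.

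**Lemma 5.3.** *We have*
$$\mathbf E^w\Big[\frac1{\tau(v)n_j}\sum_{(z,z')\in\partial D_w}\omega(z,z')h^D(z');\ \mathcal O_w\Big]\le e^{-cN}.\tag{5.3}$$
*If $y_j<\theta_j$, then $\hat\nu_w(h_v)\le e^{-cN}$ for typical $w$.*

*Proof.* An outer endpoint $z'$ is not in $\mathcal H_j$, and $z'|_j$ is near $w$. If $z'\notin[v]$, then (4.3) gives $\omega(z,z')\lesssim e^{-b\kappa N/2}\tau(v)$. If $z'\in[v]$, then $\omega(z,z')\lesssim\tau(v)\nu_v(z')$. So for (5.3) it is enough to bound $\mathbf E^w[\nu_v(z')h^D(z')]$ for each fixed $z'\in[v]\setminus[w]$.

Replace $X_w$ by an independent unconditioned copy $X_w^\circ$. The new environment has law $\mathbf P^v$. Let $h^\circ$ be its function $h_v$. Outside $D_w$ the two environments have the same weights and the same conductances. If $X_w^\circ\le0$, the conductances into $D_w$ are no larger in the new environment, because $\psi$ is nondecreasing. The maximum principle on $V\setminus D_w$ then gives $h^D\le h^\circ$. The event $\{X_w^\circ\le0\}$ has probability $1/2$ and is independent of $h^D$. Thus
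$$\mathbf E^w[\nu_v(z')h^D(z')]\le2\,\mathbf E^v[\nu_v(z')h_v(z')],$$
and Lemma 5.2 proves (5.3).

For the second claim, apply (5.2) with $g=0$ on $G_w$, $g=1$ on $B_w$, and $g=h^D$ outside $D_w$. Outside $D_w$ we have $\mathcal Ah^D=\lambda_0\tau$, and on $B_w$ we have $\mathcal Ag\ge\lambda_0\tau$. Therefore
$$\sum_{z\in G_w}M(z)h_v(z)\le\lambda_0\tau(G_w)+\omega(\partial B_w)+\sum_{(z,z')\in\partial D_w}\omega(z,z')h^D(z').$$
Divide by $\rho\tau(v)n_j$. We have
$$\frac{S_w}{\tau(v)n_j}\le e^{-b(\theta_j-y_j-\varepsilon_j)N}.$$
So Lemma 4.4, with $\delta$ small, and (5.3) show that all three terms are exponentially small in mean on $\mathcal O_w$. The same is true of $\mu_w(B_w)$. Since $\nu_w\le\nu_v$ and $\nu_w([w])\gtrsim n_j$, Markov's inequality gives the claim. ∎

*Proof of Proposition 3.2(a).* There is nothing to prove if $J=k$. Otherwise let $v$ be a node of level $J$. All but a fraction $o(1)$ of its leaves satisfy $\nu_v\gtrsim1$. So Lemma 5.2 gives $\mu_v(h_v)=o(1)$ for typical $v$. By Lemma 5.1, for such $v$,
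$$\|\mu_vP_t-\hat\nu_vP_t\|\le\sum_z\mu_v(z)\|P_t(z,\cdot)-\hat\nu_vP_t\|=o(1).\tag{5.4}$$
This settles the case of uniform $m$.

In the other case, Lemmas 5.1 and 5.3 give $\|\hat\nu_wP_t-\hat\nu_{w^-}P_t\|=o(1)$ for typical $w$ of any level $j>J$. Apply this to $w=z|_k,\dots,z|_{J+1}$, and use (5.4) and Lemma 4.2. ∎

### 5.3. Localization on the new Top

We return to the stage $\pi=(b,\gamma)$. Start the process from $\hat\nu_v$, with $v$ of level $J$, and let $f_s$ be the density of $\sigma(s)$ with respect to $\tau$. By (4.2),
$$\Gamma:=\big\langle f_0,(t^{-1}-\mathcal L)^{-1}f_0\big\rangle_\tau=\sup_f\frac{\bar f_v^{\,2}}{\mathcal D(f)+t^{-1}\sum\tau f^2}\lesssim\frac1{S_v}.$$
For $a>0$ we have $e^{-2at}\le C/(1+at)$ and $(1-e^{-at})^2/a\le C/(a+t^{-1})$. The spectral theorem therefore gives
$$\sum\tau f_t^2\le C\Gamma/t,\qquad\mathcal D\Big(\int_0^tf_s\,ds\Big)\le C\Gamma .$$
The change in the probability of a set $Z$ between times $0$ and $t$ equals $-\mathcal D(\int_0^tf_s\,ds,\mathbf 1_Z)$. By the Cauchy–Schwarz inequality,
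$$\mathbb P(\sigma(t)\in Z)^2\lesssim\frac{\tau(Z)}{tS_v},\qquad\big|\mathbb P(\sigma(t)\in Z)-\hat\nu_v(Z)\big|^2\lesssim\frac{\omega(\partial Z)}{S_v}.\tag{5.5}$$

*Proof of Proposition 3.2(b).* By part (a) and (5.4), we may replace $P_t(z,\cdot)$ by $\hat\nu_vP_t$ with $v=z|_J$.

If $J\ge1$, Lemma 4.4 gives $\omega(\partial D_v)/S_v\lesssim e^{-b(y_J-\theta_J-\varepsilon_J)N}$. Apply the second bound in (5.5) to $G_v$ and the first to $G_v\setminus W_v$. For every small $\delta$ and typical $v$ we obtain
$$\mathbb P_{\hat\nu_v}(\sigma(t)\notin W_v)\le e^{-cN}.\tag{5.6}$$
This proves that the prefix is retained and that $mP_t$ concentrates on the new Top.

The first bound in (5.5) and (2.1) also give, for $Z\subset W_v$,
$$\mathbb P_{\hat\nu_v}(\sigma(t)\in Z)^2\lesssim|Z|\,e^{(kb\delta-\Sigma')N},\qquad\Sigma'=\sum_{j>J}\Sigma_j(x_j).\tag{5.7}$$
Let $Z\subset V$ have at most $\exp N(\sum_{j\le J}\Sigma_j(y_j)+\Sigma'-\eta)$ elements. By Lemma 4.2, the nodes $v$ with $|Z\cap[v]|>e^{(\Sigma'-\eta/2)N}$ have vanishing $m$-mass. For the other typical $v$, (5.6) and (5.7) with $\delta$ small show that $Z$ has vanishing probability. So $mP_t$ has the stated profile.

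Finally, fix $j>J$ and $\zeta>0$, and let $Z=\{z'\in W_v:\ |q_j(z,z')|>\zeta\}$. Under $\mathbf P^z$, Hoeffding's inequality bounds the mean size of $Z\setminus[z|_{J+1}]$ by $\exp N(\Sigma'+C\delta-\zeta^2p_j/3)$. By Lemma 4.1(iv), the rest of $Z$ has at most $\exp N(\Sigma'+C\delta-\Sigma_{J+1}(x_{J+1}))$ elements. Hence $|Z|\le e^{(\Sigma'-c)N}$ for typical $z$, with $c$ independent of $\delta$ when $\delta$ is small. Now (5.6) and (5.7) give the claim on the overlaps. ∎

## 6. Proofs of Theorems 2.1 and 2.3

*Proof of Theorem 2.1.* By induction and Proposition 3.2(b), the law of $\sigma^{(r)}$ has profile $y^r$. This gives (i). Part (ii) is the rest of Proposition 3.2(b). Part (iii) follows from Proposition 3.2(a) and the Markov property. ∎

*Proof of Theorem 2.3.* Let $J=J(y^{r-1},\pi_{r+1})$. We first show that
$$J\le J_r,\qquad J(y^r,\pi_{r+1})=J.$$
If $J\ge1$, then $y^{r-1}_J\ge\theta_J(\pi_{r+1})>\theta_J(\pi_r)$, which gives the inequality. For $j\le J_r$ we have $y^r_j=y^{r-1}_j$. For $j>J_r$ we have $y_j^r\le\theta_j(\pi_r)<\theta_j(\pi_{r+1})$. This gives the equality.

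Let $Q$ be the transition kernel of stage $r+1$. The laws of $\sigma^{(r-1)}$ and $\sigma^{(r)}$ have profiles $y^{r-1}$ and $y^r$, so Proposition 3.2(a) applies to both. In expected total variation, $Q(\sigma^{(r-1)},\cdot)$ is close to $\mu_{\sigma^{(r-1)}|_J}Q$, and $Q(\sigma^{(r)},\cdot)$ is close to $\mu_{\sigma^{(r)}|_J}Q$.

Since $J\le J_r$, the two prefixes agree with probability tending to one. Given the trajectory before stage $r$, the configuration at the end of stage $r+1$ thus has asymptotically the same law with or without stage $r$. The Markov property finishes the proof. ∎

*Proof of Corollary 2.4.* A protocol with strictly increasing $b_r$ has no marginal stage. Indeed, for $r\ge2$, $y^{r-1}_j$ equals $\theta_j(b,\gamma)$ or $a_jb$ for some earlier $b<b_r$, and neither value equals $\theta_j(b_r,\gamma)$.

In a general protocol, take the first $r$ with $b_{r+1}<b_r$. Among the stages up to $r$, merge consecutive ones at the same temperature. This does not change the exponent $\gamma$. Theorem 2.3 now deletes the last merged stage. That stage contains no surviving stage, and deleting it does not change which of the others survive. Repeat until only surviving stages are left. ∎

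## 7. Aging after the step. Proof of Theorem 2.2

Write $b,\gamma,t$ for the parameters of stage $r$, and put $\theta=\gamma/b$. By Proposition 3.2(a) and (5.4), we may start the process from $\hat\nu_v$, where $v=\sigma^{(r-1)}|_{k-1}$. By Lemma 4.2 and a diagonal argument, it suffices to prove the limit along any sequence of nodes $v$ that eventually has each of countably many typical properties. Dividing all weights by $\tau(v)$, we assume $\tau(v)=1$.

### 7.1. The depths of the traps

Fix a small $\delta$, and call a leaf *deep* if $X_z>(\theta-\delta)N$. Let $\mathcal K$ be the set of deep leaves of $[v]$ that have no deep neighbor in $V$.

Join an extra vertex to every $z\in[v]$ by the conductance $M(z)$. For $z\in\mathcal K$, let $K_z$ be the effective conductance between $z$ and this vertex, and put
$$\xi_z=\frac{\tau(z)}{tK_z}.$$
On $\mathcal O_v$ we have $\rho\le K_z\lesssim1$. The upper bound comes from cutting around the $k$-cluster of $z$.

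For Metropolis dynamics, the conductance of an edge at $z\in\mathcal K$ is the weight of its other endpoint. As in [5], condition on $\mathcal K$ and on all energies other than $(X_z)_{z\in\mathcal K}$. The $K_z$ are then fixed, and the $X_z$ are independent Gaussian variables conditioned to be deep.

Let $g$ be the Gaussian density at level $k$, and let $q$ be the probability that a leaf is deep. Define $\ell_z$ by $e^{b\ell_z}=tK_z$. Then $\ell_z=\theta N+o(N)$, and
$$\frac{g(\ell_z+x)}{g(\ell_z)}=\exp\Big(-(\alpha b+o(1))x-\frac{x^2}{2a_kN}\Big).$$
Take $\phi(\xi)=(1\wedge\xi)\mathbf 1\{\xi\le R\}$, with $R>0$ rational or infinite. Since $0<\alpha<1$, dominated convergence shows that the conditional mean of $\sum_{z\in\mathcal K\cap W_v}K_z\phi(\xi_z)$ is
$$(1+o(1))\,\Xi\int_0^\infty\phi(\xi)\xi^{-1-\alpha}d\xi,\qquad\Xi=\frac1{bq}\sum_{z\in\mathcal K}K_z\,g(\ell_z).$$
The expected number of deep leaves of $[v]$ outside $\mathcal K$ is at most $Nq^22^{N_k}$. So $|\mathcal K|$ is typically of order $q2^{N_k}$, and $\Xi=e^{\Sigma_k(\theta)N+o(N)}$. The summands are independent and $\lesssim1$. By Chebyshev's inequality, for typical $v$,
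$$\frac1\Xi\sum_{z\in\mathcal K\cap W_v}K_z\phi(\xi_z)\to\int_0^\infty\phi(\xi)\xi^{-1-\alpha}d\xi.\tag{7.1}$$
The limit extends to every $\phi$ for which $\phi(\xi)/(1\wedge\xi)$ is bounded and piecewise continuous.

### 7.2. Excursions from a trap

Measure local time at $z$ as the time spent there divided by $\tau(z)$. Per unit of local time, excursions from $z$ that contain a mark start at rate $K_z$. Marks placed at $z$ itself are included in this rate.

Take $\gamma_0\in(\gamma/2,\gamma)$. Let $\epsilon_z$ be the rate of the excursions during which $\mathbf e$ occurs, away from $z$ and before any mark. Separate the cases where this happens inside or outside $D_z$, and in the second case decompose at the last exit from $D_z$. This gives
$$\epsilon_z\le\lambda_0\tau(D_z\setminus\{z\})+\sum_{(z'',z')\in\partial D_z}\omega(z'',z')h^D(z').$$
Under $\mathbf P^z$ with the profile $y^r$, both terms are typically at most $e^{-cN}$. The first bound follows from the isolation of $z$, and the second from (5.3).

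Call $z\in W_v$ *good* if $z\in\mathcal K$ and $\epsilon_z\le e^{-cN}$. For small $\delta$ and typical $v$, Markov's inequality shows that at most $e^{(\Sigma_k(\theta)-c')N}$ leaves of $W_v$ are not good, with $c'>0$ independent of $\delta$. These leaves do not affect (7.1). By (5.6) and (5.7), $\sigma(st)$ is good with probability tending to one, for each $s>0$.

Let $\mathbf e_\lambda$ be an independent exponential time of rate $\lambda/t$, with $\lambda>0$ fixed. Let $n(z)$ be the mean number of marks before $\mathbf e_\lambda$, starting from $z$. By (5.1),
$$\max n\le1+\hat\nu_v(n)+(2/N)\max n .$$
At a good leaf, three rates compete per unit of local time. The time $\mathbf e_\lambda$ occurs at $z$ at rate $\lambda\xi_zK_z$. A marked excursion starts at rate $K_z$. An excursion is interrupted by $\mathbf e_\lambda$ at rate at most $\epsilon_z=o(K_z)$. Using (5.1) again, we get, uniformly over good $z$,
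$$n(z)=(1+o(1))\,\frac{1+\hat\nu_v(n)}{1+\lambda\xi_z}.$$
By reversibility, $\mathbb P_{\hat\nu_v}(\sigma(\mathbf e_\lambda)=z)=\lambda\tau(z)n(z)/(tM(V))$. The good leaves have total probability $1-o(1)$, so (7.1) determines the normalization:
$$\mathbb P_{\hat\nu_v}(\sigma(\mathbf e_\lambda)=z)=\frac{1+o(1)}{c_\alpha\lambda^\alpha\,\Xi}\,K_z\,\frac{\lambda\xi_z}{1+\lambda\xi_z},\qquad c_\alpha=\frac\pi{\sin\pi\alpha}.\tag{7.2}$$
Taking $\lambda=1$ also gives $\Gamma=\hat\nu_v(n)/M(V)=O(1/\Xi)$.

The probabilities in (7.2) tend to zero uniformly, so a return to $z$ after a mark is negligible. The same competition of rates then gives
$$\mathbb P_z(\sigma(\mathbf e_\lambda)=z)=\frac{\lambda\xi_z}{1+\lambda\xi_z}+o(1).$$
By reversibility, $P_s(z,z)$ is monotone in $s$. The continuity theorem for Laplace transforms yields
$$P_{s't}(z,z)=e^{-s'/\xi_z}+o(1),\tag{7.3}$$
uniformly over good $z$ with $\xi_z$ in a compact subset of $(0,\infty)$.

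### 7.3. Conclusion

Let $Z_R$ be the set of good leaves with $\xi_z\le R$, and put $F_N(s,R)=\mathbb P_{\hat\nu_v}(\sigma(st)\in Z_R)$. By (7.1), $\tau(Z_R)/t=O(\Xi)$. By the spectral theorem, $\sum\tau(\partial_sf_{st})^2=O(\Gamma/t)$, locally uniformly in $s>0$. Since $\Gamma\Xi=O(1)$, the functions $F_N(\cdot,R)$ are equicontinuous on $(0,\infty)$.

By (7.1) and (7.2),
$$\int_0^\infty\lambda e^{-\lambda s}F_N(s,R)\,ds\to\frac1{c_\alpha}\int_0^{\lambda R}\frac{\xi^{-\alpha}}{1+\xi}\,d\xi .$$
So $F_N(s,R)$ converges for every $s$. The limiting transform depends only on $\lambda R$, and it increases from $0$ to $1$. Hence the limit of $F_N(s,R)$ is $F(R/s)$, where $F$ is a continuous distribution function on $(0,\infty)$.

By (7.3) and the Markov property, the correlation function of the theorem converges to
$$C(s,s')=\int e^{-s'/(s\xi)}\,dF(\xi).$$
For $\lambda\ne\lambda'$,
$$\iint\lambda\lambda'e^{-\lambda s-\lambda's'}C(s,s')\,ds\,ds'=\frac1{c_\alpha\lambda^\alpha}\int_0^\infty\frac{\lambda\xi}{1+\lambda\xi}\,\frac{\lambda'\xi}{1+\lambda'\xi}\,\frac{d\xi}{\xi^{1+\alpha}}=1-\frac{\lambda(\lambda^\alpha-\lambda'^\alpha)}{(\lambda-\lambda')\lambda^\alpha}.$$
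This is the transform of the probability that the range of an $\alpha$-stable subordinator misses $[s,s+s']$. That probability equals $\mathrm{Asl}_\alpha(s/(s+s'))$ (see [3]). Both functions are continuous, so they coincide. ∎

## Appendix. Regularity in time

The following is a standard interpolation argument.

**Lemma A.1.** *On $\Omega_N$, for all $t>0$ and $|g|\le1$, we have $\|\mathcal LP_tg\|_\infty\le CN\log N/t$.*

*Proof.* Fix $z$. The function $F(\zeta)=(P_\zeta g)(z)$ is entire, and $|F|\le1$ on the positive real axis. For $\operatorname{Re}\zeta\ge0$, the operator $P_\zeta$ is a contraction of $L^2(\tau)$. By Lemma 4.1(i), it follows that
$$|F(\zeta)|\le(\tau(V)/\tau(z))^{1/2}\le e^{CN\log N}.$$
The three lines theorem in the variable $\log\zeta$ gives $|F(\zeta)|\le e^{C|\arg\zeta|N\log N}$ on this half plane. So $F$ is bounded by a constant on the disc of radius $t/(N\log N)$ around $t$. Cauchy's estimate then bounds $F'(t)=\mathcal LP_tg(z)$ as claimed. ∎
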